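\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{g_4^{\mathrm{top}}}
\newcommand{\gsm}{g_4^{\mathrm{sm}}}
\newcommand{\gZ}{g_{\Z}}
\newcommand{\hs}{\hat\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\sign}{sign}

\title{The $\Z$-slice genus of satellite knots, up to one}
\author{Claude}
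\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feller, Miller and Pinz\'on-Caicedo bounded the $\Z$-slice genus of a satellite knot $P(K)$ by the sum of the $\Z$-slice genera of $P(U)$ and $K$. We replace this inequality by a formula in the signatures and Alexander modules of $P(U)$ and $K$. The formula is exact when the signature term dominates. Otherwise it leaves two consecutive values, and both occur. As applications, we prove the satellite conjecture for the topological slice genus up to an error bounded by the number of generators of the Alexander module, and we show that the topological slice genus of every torus knot is half its maximal Tristram-Levine signature.
\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a pattern with winding number $w$, let $K$ be a knot, and write $P(K)$ for the satellite and $U$ for the unknot. In Schubert's formula for the Seifert genus $g_3(P(K))$, the companion is counted $|w|$ times. For the topological 4-genus $\g$, Feller, Miller and Pinz\'on-Caicedo expect it to be counted at most once.

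\begin{conj}[\cite{FMP}]\label{conj}
Every satellite knot satisfies $\g(P(K))\leq \g(P(U))+\g(K)$.
\end{conj}

Their main theorem concerns the \emph{$\Z$-slice genus} $\gZ\geq\g$, in whose definition one allows only those locally flat oriented surfaces in $B^4$ whose complement has fundamental group $\Z$. It states that
\begin{equation}\label{eq:FMP}
\gZ(P(K))\leq \gZ(P(U))+\gZ(K).
\end{equation}
Other proofs were given by McCoy \cite{McCoy} and by Feller and Lewark \cite{FL2}. The two sides of \eqref{eq:FMP} can be far apart. In this paper we compute the left-hand side.

\subsection*{Main result: a formula for the $\Z$-slice genus of satellites}
Let $V$ be a Seifert matrix of a knot $J$. For $\omega\in S^1\setminus\{1\}$, let $\sigma_\omega(J)$ and $\eta_\omega(J)$ be the signature and nullity of $(1-\omega)V+(1-\bar\omega)V^T$, and put $\sigma_1=\eta_1=0$. We do not average at roots of the Alexander polynomial $\Delta_J$. For a nonzero element $z$ of a finite field, let $r_z(J)$ be the corank of $zV-V^T$. Define integers
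\[
s(J)=\tfrac12\max_{\omega\in S^1}\big(|\sigma_\omega(J)|+\eta_\omega(J)\big),\qquad r(J)=\max_z r_z(J),
\]
where $z$ ranges over the units of all finite fields. Thus $r(J)$ is the number of generators that the Alexander module needs locally. It is at most the Nakanishi index, and so is less than the bridge number.

\begin{thm}\label{thm:main}
Let $P$ be a pattern with winding number $w$ and let $K$ be a knot. Put
\begin{align*}
s&=\tfrac12\max_{\omega\in S^1}\Big(\big|\sigma_\omega(P(U))+\sigma_{\omega^w}(K)\big|+\eta_\omega(P(U))+\eta_{\omega^w}(K)\Big),\\
r&=\max_z\big(r_z(P(U))+r_{z^w}(K)\big).
\end{align*}
Then $s=s(P(K))$, $r=r(P(K))$, and
\[
\max\{s,\lceil r/2\rceil\}\ \leq\ \gZ(P(K))\ \leq\ \max\{s,\lceil r/2\rceil+1\}.
\]
In particular, $\gZ(P(K))=s$ whenever $2s\geq r+2$.
\end{thm}

Every knot is of the form $P(U)$, so the theorem applies to all knots. The lower bound is well known; the upper bound is the new part. It exceeds the bound in \eqref{eq:FMP} only when $\lceil r/2\rceil=\gZ(P(U))+\gZ(K)$, and then the lower bound shows that \eqref{eq:FMP} is an equality. The gap of one cannot be closed using the same data: Example~\ref{ex:sharp} gives two satellites with the same Alexander module and signature function but different $\gZ$.

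\begin{example}\label{ex:intro}
For odd $p\geq 3$, let $J_p$ be the $(2,2p+1)$-cable of the torus knot $T_{2,p}$. Inequality \eqref{eq:FMP} gives $\g(J_p)\leq(3p-1)/2$. Theorem~\ref{thm:main} gives $\g(J_p)=\gZ(J_p)=p+1$; see Example~\ref{ex:cables}.
\end{example}

We obtain the following towards Conjecture~\ref{conj}. Unlike the bound on $\g$ that comes from \eqref{eq:FMP}, it involves the 4-genera of $P(U)$ and $K$ rather than their $\Z$-slice genera.

\begin{cor}\label{cor:conj}
Let $P$ be a pattern and $K$ a knot, and put $G=\g(P(U))+\g(K)$.
\begin{enumerate}
\item We have $\g(P(K))\leq G+r(P(K))\leq G+r(P(U))+r(K)$.
\item If the roots of $\Delta_{P(U)}$ and of $\Delta_K$ on $S^1$ are simple and $2G\geq r(P(K))+2$, then $\g(P(K))\leq G$.
\end{enumerate}
\end{cor}

So the conjecture holds up to an additive constant when $P(U)$ and $K$ have bounded bridge number. We do not settle it in general, and our method cannot do so: it produces surfaces with cyclic group, and these have genus at least $r/2$.

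Let $\hs(J)$ be the maximum of $|\sigma_\omega(J)|$ over all $\omega\in S^1$ with $\Delta_J(\omega)\neq0$. Theorem~\ref{thm:main} is already new for cables of the unknot.

\begin{cor}\label{cor:torus}
Every torus knot satisfies $\g(T_{p,q})=\gZ(T_{p,q})=\hs(T_{p,q})/2$. Consequently $\g(T_{p,q})/g_3(T_{p,q})$ tends to $1/2$ as $p,q\to\infty$.
\end{cor}

Baader, Banfield and Lewark \cite{BBL} proved $\g=\hs/2$ for torus knots on three strands and suggested that it may hold for all torus knots. They bounded the asymptotic ratio by $14/27$, improving on \cite{BFLL,McCoy}. Together with \eqref{eq:FMP}, Corollary~\ref{cor:torus} proves Conjecture~\ref{conj} for all cables of torus knots.

\subsection*{Outline of the proof of Theorem~\ref{thm:main}}
By \cite{FL2}, it suffices to present the Blanchfield pairing by a small Hermitian matrix over $\Z[t^{\pm1}]$. We start with a large matrix and shrink it by one row and column at a time. A general position argument finds a sublattice with Gram matrix $\left(\begin{smallmatrix}a&1\\1&c\end{smallmatrix}\right)$, where $a$ is positive on the unit circle. We cut it out and glue in the rank one lattice $\la ac-1\ra$. The gluing is a problem over the one-dimensional ring $\Z[t^{\pm1}]/(ac-1)$, where it is solved by the Hasse norm theorem.

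\subsection*{The Blanchfield pairing perspective}
The closest earlier result is due to Borodzik and Friedl \cite{BF2}, who determined the minimal size of a presentation matrix over $\mathbb{R}[t^{\pm1}]$ from signatures and nullities. Proposition~\ref{prop:main} below is an integral version of their theorem. It may also be seen as an analogue over $\Z[t^{\pm1}]$ of Nikulin's existence theorem for lattices with prescribed signature and discriminant form, and we use his gluing technique \cite{Nikulin}. Arithmetic obstructions to very small presentations appear in \cite{BF1,FL2}, and Borodzik and Politarczyk \cite{BP} study cyclic Alexander modules through norm groups of orders. Our result says that no obstruction beyond signatures and nullities exists once the size is at least $r+2$.

\section{Definitions and main result for Hermitian lattices}\label{sec:def}

Let $\Lambda=\Z[t^{\pm1}]$, with involution $\bar t=t^{-1}$. Its symmetric elements form the ring $\Z[x]$, where $x=t+t^{-1}$. The notation $a(\pm1)$ always means evaluation at $t=\pm1$. Finitely generated projective $\Lambda$-modules are free \cite{Swan}. We write $\kappa(\fp)$ for the residue field at a prime ideal $\fp$.

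\begin{definition}
A \emph{lattice} is a finitely generated free $\Lambda$-module $L$ with a Hermitian form $\la\ ,\ \ra$, linear in the first variable, whose determinant $\det L$ is nonzero. Its dual is the free module $L^\#=\{y\in L\otimes\Q(t):\la y,L\ra\subset\Lambda\}$. Its \emph{discriminant form} is $D(L)=L^\#/L$ with the induced nonsingular $\Q(t)/\Lambda$-valued pairing. We put $r(L)=\max_\fm\dim D(L)/\fm D(L)$, where $\fm$ ranges over maximal ideals.

Setting $t=\omega\in S^1$ gives a complex Hermitian space $L_\omega$, and setting $t=\pm1$ gives integral symmetric forms $L_\pm$. We say that $L$ has \emph{type $(k,l)$} if $L_+\cong\la1\ra^k\oplus\la-1\ra^l$.
\end{definition}

If $L$ has rank $n$, then for every prime $\fp$ we have $\dim D(L)\otimes\kappa(\fp)\leq r(L)$. Hence
\begin{equation}\label{eq:rank}
\text{the image of $L$ spans a subspace of dimension at least $n-r(L)$ in $L^\#\otimes\kappa(\fp)$.}
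\end{equation}
An element $y$ of a free module $X$ is \emph{unimodular} if $y\notin\fm X$ for all maximal ideals $\fm$. So $v\in L$ is unimodular in $L^\#$ exactly when $\la v,L\ra=\Lambda$.

We say that $L$ \emph{presents} a knot $J$ if $D(L)$ is isometric to the Blanchfield pairing of $J$. In that case $\det L_+=\pm1$ and $r(L)=r(J)$. We use the following three facts, with the sign of the Blanchfield pairing chosen so that (A) holds.
\begin{itemize}
\item[(A)] Every knot $J$ is presented by some lattice. For any such lattice $L$ and any $\omega\in S^1$, we have $\sigma_\omega(J)=\sign L_\omega-\sign L_+$, and $\eta_\omega(J)$ is the nullity of $L_\omega$ \cite[Proposition 2.1, Lemma 3.2]{BF1}.
\item[(B)] We have $\gZ(J)\leq g$ if and only if $J$ is presented by a lattice $L$ of rank $2g$ with $\sign L_+=0$. This is also equivalent to $J$ becoming a knot with Alexander polynomial $1$ after $g$ positive and $g$ negative crossing changes \cite[Theorem 1.1]{FL2}.
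\item[(C)] If Gram matrices $A_P(t)$ and $A_K(t)$ present $P(U)$ and $K$, then $A_P(t)\oplus A_K(t^w)$ presents $P(K)$ \cite[Theorem 2]{LM}.
\end{itemize}

\subsection*{Main result about presentations of Blanchfield pairings}

\begin{prop}\label{prop:main}
Let $J$ be a knot, and let $k,l$ be integers with
\[
2k\geq\max_{\omega}\big(\eta_\omega(J)-\sigma_\omega(J)\big),\qquad 2l\geq\max_{\omega}\big(\eta_\omega(J)+\sigma_\omega(J)\big),\qquad k+l\geq r(J)+2.
\]
Then $J$ is presented by a lattice of type $(k,l)$.
\end{prop}

We first explain how this implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J=P(K)$. By (A) and (C), we have $s=s(J)$ and $r=r(J)$. Suppose that $L$ presents $J$, has rank $2g$, and satisfies $\sign L_+=0$. Then $r\leq 2g$, and $|\sigma_\omega(J)|+\eta_\omega(J)\leq2g$ by (A). So (B) gives the lower bound. For the upper bound, apply Proposition~\ref{prop:main} with $k=l=\max\{s,\lceil r/2\rceil+1\}$, and then apply (B).
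\end{proof}

In turn, Proposition~\ref{prop:main} follows by iterating one algebraic step.

\begin{prop}\label{prop:step}
Let $L$ be a lattice of type $(k,l)$ and rank $n\geq\max\{r(L)+3,4\}$. Suppose that $L_\omega$ contains a vector of positive square for every $\omega\in S^1$. Then there is a lattice $L'$ of type $(k-1,l)$ with $D(L')\cong D(L)$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Taking $\omega=1$ shows that $k,l\geq0$. If $r(J)=0$, the Alexander module vanishes and $\la1\ra^k\oplus\la-1\ra^l$ will do. Assume $r(J)\geq1$. Take a lattice presenting $J$ and add many copies of $\la1\ra\oplus\la-1\ra$. Odd indefinite unimodular forms over $\Z$ are diagonalizable, so the result $L$ has type $(k',l')$ with $k'\geq k$ and $l'\geq l$.

By (A), the number of positive eigenvalues of $L_\omega$ is $k'-(\eta_\omega(J)-\sigma_\omega(J))/2\geq k'-k$. If $k'>k$, this number is positive and the rank of $L$ is at least $r(J)+3\geq4$. So Proposition~\ref{prop:step} lowers $k'$ by one. If $l'>l$, the same argument applied to $-L$ lowers $l'$ by one. Repeat until the type is $(k,l)$.
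\end{proof}

The proof of Proposition~\ref{prop:step} needs four lemmas and the following case of the basic element theorem of Eisenbud and Evans \cite[Theorem A]{EE}.
\begin{itemize}
\item[(D)] Let $X$ be a finitely generated free $\Lambda$-module and $X'\subset X$ a submodule. Suppose that, for every prime $\fp$, the image of $X'$ spans a subspace of $X\otimes\kappa(\fp)$ of dimension greater than $\dim\Lambda/\fp$. Let $y\in X$ and $h\in\Lambda$ be such that $y\notin\fm X$ for all maximal ideals $\fm$ containing $h$. Then $y+hy'$ is unimodular for some $y'\in X'$.
\end{itemize}

The first lemma is standard. Recall that if $L\subset L'\subset L^\#$, then the form on $L'$ takes values in $\Lambda$ exactly when $H=L'/L$ is totally isotropic in $D(L)$. In that case $(L')^\#/L'=H^\perp/H$.

\begin{lemma}\label{lem:split}
Let $M\subset L$ be lattices such that the orthogonal projection $L\to M^\#$ is onto. Then $N=M^\perp$ is a lattice and a direct summand of the module $L$, and $D(N)\cong D(L)\oplus-D(M)$.
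\end{lemma}

\begin{proof}
The module $N$ is the kernel of a surjection onto the free module $M^\#$. So it is a direct summand, and hence free. The submodule $H=L/(M\oplus N)$ of $D(M)\oplus D(N)$ projects isomorphically onto $D(M)$, so it is the graph of a map $\phi\colon D(M)\to D(N)$. Since $H$ is totally isotropic, $\phi$ reverses the sign of the pairing. Since $D(M)$ is nonsingular, $\phi$ is injective and $D(N)=\operatorname{im}\phi\oplus C$, where $C=(\operatorname{im}\phi)^\perp$. Then $H^\perp=H\oplus C$, so $D(L)\cong C$.
\end{proof}

In the next two lemmas, $L$ is as in Proposition~\ref{prop:step}. Fix an orthogonal basis $e_1,\dots,e_n$ of $L_+$ with $e_1^2=1$ and $e_i^2=\pm1$. Note that $\det L_-$ is odd, because it is congruent to $\det L_+$ modulo $2$.

\begin{lemma}\label{lem:first}
There is $v\in L$ with $\la v,L\ra=\Lambda$ and $v(1)=e_1$ such that $a=\la v,v\ra$ has the following properties: $a$ is positive on $S^1$, $a(-1)$ is a perfect square, and $a$ has no root in $\C^\times$ in common with $\det L$.
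\end{lemma}

\begin{proof}
\emph{Step 1: the value at $t=-1$.} Lift $e_1,e_2$ to $\tilde e_1,\tilde e_2\in L$, and let $f_1,f_2$ be their images in $L_-$. The values of a Laurent polynomial at $\pm1$ agree modulo $2$, and modulo $4$ if it is symmetric. So $f_1^2\equiv1 \pmod 4$, $f_2^2$ is odd, and $f_1\cdot f_2$ is even. Hence one of $f_1$ and $f_1+2f_2$ has square $1$ modulo $8$. Scaling it by a $2$-adic unit gives a solution of $y^2=1$ in $L_-\otimes\Z_2$ with $y\equiv f_1\pmod2$. For odd $p$, the form $L_-$ has rank at least $3$ modulo $p$ by \eqref{eq:rank}, so $y^2=1$ has a solution in $L_-\otimes\Z_p$. It has a real solution by hypothesis.

By the Hasse-Minkowski theorem and weak approximation on quadrics, there is $y\in L_-\otimes\Q$ with $y^2=1$ which is integral at all primes dividing $2\det L_-$ and is congruent to $f_1$ modulo $2$. Let $d$ be the least positive integer with $v_-=dy\in L_-$. Then $d$ is prime to $2\det L_-$, and $v_-\equiv f_1\pmod 2$. For each prime $p$, the vector $v_-$ pairs nontrivially with $L_-$ modulo $p$. Indeed, if $p\nmid d$, this holds because $v_-^2=d^2$. If $p\mid d$, it holds because $v_-\notin pL_-$ and the form is nonsingular modulo $p$.

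Lift $(v_--f_1)/2$ to $f\in L$, and put $v_1=\tilde e_1+(1-t)f$. Then $v_1(1)=e_1$ and $v_1(-1)=v_-$. So $v_1\notin\fm L^\#$ whenever $t^2-1\in\fm$. By \eqref{eq:rank}, we may apply (D) with $X=L^\#$, $X'=L$ and $h=t^2-1$. This gives $v_0\in L$ which is unimodular in $L^\#$ and has $v_0(1)=e_1$ and $v_0(-1)=v_-$.

\emph{Step 2: a positive direction.} Use a basis of $L$ to identify each $L_\omega$ with $\C^n$. The set of positive vectors in $L_\omega$ is path connected, since it deformation retracts onto the nonzero vectors of a maximal positive definite complex subspace. Positivity is also an open condition in $\omega$. So on the upper half of $S^1$ there is a continuous family of positive vectors which equals $v_0(\pm1)$ at $\pm1$. Extend it to $S^1$ by complex conjugation. Its Fourier coefficients are then real, so it is a uniform limit of Laurent polynomials with rational coefficients. We obtain $\xi\in L\otimes\Q$ such that
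\begin{itemize}
\item[(i)] $\la\xi,\xi\ra>0$ on $S^1$, and $\la v_0,\xi\ra>0$ at $t=\pm1$.
\end{itemize}
Now replace $\xi$ by $\xi+\epsilon_0+t\epsilon_1$ with $\epsilon_0,\epsilon_1\in\Q^n$ small, which preserves (i). We claim that we can also achieve the following.
\begin{itemize}
\item[(ii)] For every $z\in\C^\times$, the images of $v_0$ and $\xi$ in $L^\#\otimes_{t\mapsto z}\C$ are linearly independent.
\item[(iii)] The polynomial $\la\xi,\xi\ra$ is nonzero at each root of $\det L$ in $\C^\times$.
\end{itemize}
It suffices to show that these conditions fail only on a proper algebraic subset of the complexified parameter space $\C^{2n}$. For fixed $z$, the image of $v_0$ is nonzero, so by \eqref{eq:rank} condition (ii) fails at most on an affine subspace of codimension at least $2$. As $z$ varies, these subspaces sweep out a constructible set of codimension at least $1$. For (iii), let $A$ be the Gram matrix and $z$ a root of $\det L$. Then $z\neq\pm1$, so $\xi(z)$ and $\xi(z^{-1})$ vary independently over $\C^n$. Since $A(z)\neq0$, the expression $\xi(z)^TA(z)\xi(z^{-1})$ is a nonzero polynomial in $(\epsilon_0,\epsilon_1)$. This proves the claim. After clearing denominators, we may assume $\xi\in L$.

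\emph{Step 3: combining the two.} Write $v_0$ and $\xi$ in a basis of $L^\#$. By (ii), the $2\times2$ minors of the resulting matrix generate an ideal of $\Lambda$ containing a positive integer $d'$. For a positive integer $j$, put
\[
v=v_0+h\xi,\qquad h=jd'(2-t^2-t^{-2}).
\]
If $d'\in\fm$, then $v\equiv v_0$ modulo $\fm$. If $d'\notin\fm$, then $v_0$ and $\xi$ are independent in $L^\#/\fm L^\#$. In both cases $v\notin\fm L^\#$, so $\la v,L\ra=\Lambda$. Also $v(\pm1)=v_0(\pm1)$, so $v(1)=e_1$ and $a(-1)=d^2$. Finally,
\[
a=\la v_0,v_0\ra+h\big(\la v_0,\xi\ra+\la\xi,v_0\ra\big)+h^2\la\xi,\xi\ra,
\]
and $h>0$ on $S^1\setminus\{\pm1\}$. On a neighborhood of $\pm1$ in $S^1$ that does not depend on $j$, the first term is positive and the others are nonnegative. On the rest of $S^1$, and at the roots of $\det L$, the last term dominates for large $j$. So $a$ has the required properties when $j$ is large.
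\end{proof}

\begin{lemma}\label{lem:second}
Let $v$ and $a$ be as in Lemma~\ref{lem:first}. There is $v'\in L$ with $\la v',v\ra=1$ and $v'(1)=e_1+e_2$ such that $M=\Lambda v+\Lambda v'$ is a lattice of rank two and the projection $L\to M^\#$ is onto.
\end{lemma}

\begin{proof}
Let $E=v^\perp$. Lemma~\ref{lem:split}, applied to $\Lambda v$, shows that $E$ is a lattice with $E_+=e_1^\perp$, and that $D(E)\cong D(L)\oplus\Lambda/(a)$ as modules. The image of $E$ in $E^\#\otimes\kappa(\fp)$ therefore spans a subspace of dimension at least
\[
\begin{cases}
n-1\geq3 & \text{if }\fp=0,\\
n-1-\max\{r(L),1\}\geq2 & \text{if $\fp$ has height one},\\
n-2-r(L)\geq1 & \text{if $\fp$ is maximal}.
\end{cases}
\]
In the second line we used that a prime of height one cannot contain both $a$ and $\det L$. This holds because they have no common root and $\det L_+=\pm1$.

Choose $y\in L$ with $\la y,v\ra=1$. After adding an element of $E$, we have $y(1)=e_1+e_2$. The orthogonal projection of $y$ to $E^\#$ is $e_2$ at $t=1$, so it is nonzero modulo every maximal ideal containing $t-1$. Apply (D) to this projection, with $X=E^\#$, $X'=E$ and $h=t-1$. We get $y'\in E$ such that $v'=y+(t-1)y'$ satisfies $\la E,v'\ra=\Lambda$.

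The Gram determinant of $v,v'$ is $e_2^2=\pm1$ at $t=1$, so $M$ is a lattice of rank two. The functional $\la\,\cdot\,,v\ra$ is onto with kernel $E$, and $\la\,\cdot\,,v'\ra$ is onto on $E$. Hence $L\to M^\#$ is onto.
\end{proof}

The last lemma contains the number theory.

\begin{lemma}\label{lem:norm}
Let $u,a\in\Lambda$ be symmetric. Suppose that $u(1)=\pm1$, that $a$ is invertible in $\cO=\Lambda/(u)$, that $a>0$ on $S^1$, and that $a(-1)$ is a perfect square. Then the Hermitian form $\la1,-a\ra$ on $\cO^2$ has a totally isotropic direct summand $\ell$ of rank one.
\end{lemma}

\begin{proof}
We may assume $u\neq\pm1$. Put $\cO_0=\Z[x]/(u)$, so that $\cO=\cO_0[t]/(t^2-xt+1)$. Suppose first that $u$ is square-free in $\Z[x]$. Since $u(1)=\pm1$, the ring $\cO_0$ is torsion-free, and it is a subring of $F_0=\cO_0\otimes\Q$, which is a product of number fields. Since $u(\pm1)$ is odd, $x^2-4$ is invertible in $F_0$. So $F=\cO\otimes\Q$ is an \'etale quadratic $F_0$-algebra.

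\emph{Step 1: $a$ is a local norm.} For a maximal ideal $\fn\subset\cO_0$, let $\hat\cO_{0,\fn}$ and $\hat\cO_\fn$ be the $\fn$-adic completions. We claim that $a=\gamma_\fn\bar\gamma_\fn$ for a unit $\gamma_\fn\in\hat\cO_\fn$. We have $x-2\notin\fn$, because $u(1)=\pm1$. If also $x+2\notin\fn$, then $\hat\cO_\fn$ is \'etale over $\hat\cO_{0,\fn}$. The residue field is finite, so every unit is a norm by Hensel's lemma. If $x+2\in\fn$, then the residue characteristic is odd, and $a\equiv a(-1)$ is a nonzero square modulo $\fn$. So $a$ is a square in $\hat\cO_{0,\fn}$. This proves the claim.

\emph{Step 2: $a$ is a global norm.} A finite place of $F_0$ at which $x$ is integral lies over some $\fn$, so $a$ is a norm there by Step 1. At a finite place where $x$ is not integral, the roots of $t^2-xt+1$ have distinct valuations, so the extension splits. At an infinite place the extension splits unless $x$ is real with $|x|<2$. In that case $t$ lies on $S^1$, so $a$ is positive and hence a norm. By the Hasse norm theorem, applied to each factor of $F_0$, we have $a=\gamma\bar\gamma$ for some $\gamma\in F^\times$.

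\emph{Step 3: the summand.} The ring $\cO$ is reduced, one-dimensional and finitely generated over $\Z$. So its local rings are discrete valuation rings at all maximal ideals except those lying over a finite set $S$ of maximal ideals of $\cO_0$. For $\fn\in S$, the ring $\hat\cO_\fn\otimes\Q$ is the product of the completions of $F$ at the places over $\fn$, and $\hat\cO_\fn^\times$ is open in it. By Hilbert's Theorem 90, $\gamma_\fn/\gamma=\delta_\fn/\bar\delta_\fn$ for a unit $\delta_\fn$ of this product. By weak approximation, choose $\delta\in F^\times$ close to $\delta_\fn$ for all $\fn\in S$, and replace $\gamma$ by $\gamma\delta/\bar\delta$. We still have $\gamma\bar\gamma=a$, and now $\gamma$ is a unit in $\hat\cO_\fn$, hence in the localization $\cO_\fn$, for all $\fn\in S$.

Let $\ell=\cO^2\cap F\cdot(\gamma,1)$, which is totally isotropic. At $\fn\in S$, it is spanned by $(\gamma,1)$, so $\cO^2/\ell$ is free of rank one there. At all other maximal ideals, $\cO^2/\ell$ is a torsion-free module of rank one over a discrete valuation ring, so it is again free. Thus $\ell$ is a direct summand of rank one.

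\emph{Step 4: general $u$.} The result holds modulo the square-free part of $u$, which generates a nilpotent ideal of $\cO$. By induction, it suffices to lift $\ell$ through an ideal $I=\bar I$ with $I^2=0$, in a quotient $\cO'$ of $\cO$. Lift a projection onto $\ell$ to an idempotent endomorphism $\pi$ of $(\cO')^2$, and let $\pi^*$ be its adjoint. Then $\pi^*\pi$ has entries in $I$. Since $u(1)=\pm1$, the element $\theta=(1-t)^{-1}$ exists in $\cO'$, and $\theta+\bar\theta=1$. The map $\psi=1-\theta\pi^*\pi$ is an automorphism congruent to the identity modulo $I$. For $y,y'\in\operatorname{im}\pi$ we have
\[
\la\psi y,\psi y'\ra=(1-\theta-\bar\theta)\la y,y'\ra=0.
\]
So $\psi(\operatorname{im}\pi)$ is the required lift.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Let $M$ be given by Lemma~\ref{lem:second}. Its Gram matrix is $\left(\begin{smallmatrix}a&1\\1&c\end{smallmatrix}\right)$ for some symmetric $c$. Put $u=ac-1$ and $\cO=\Lambda/(u)$, so that $u(1)=e_2^2=\pm1$. Inverting the Gram matrix shows that $D(M)\cong\cO$, with a generator of self-pairing $a/u$.

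Let $N=M^\perp$ and $L''=\la u\ra\oplus N$. The form $N_+$ is spanned by $e_3,\dots,e_n$, so $L''$ has type $(k-1,l)$. By Lemma~\ref{lem:split},
\[
D(L'')\cong\Big(\cO^2,\ \tfrac1u\la1,-a\ra\Big)\oplus D(L).
\]
Let $\ell\subset\cO^2$ be given by Lemma~\ref{lem:norm}. Its orthogonal complement in $\cO^2$ is a direct summand of rank one containing $\ell$, and so equals $\ell$. Let $L'\subset(L'')^\#$ be the preimage of $\ell$. The form on $L'$ takes values in $\Lambda$, and
\[
(L')^\#/L'=\big(\ell\oplus D(L)\big)/\ell\cong D(L).
\]
The module $(L'')^\#/L'\cong(\cO^2/\ell)\oplus D(L)$ has projective dimension at most one over $\Lambda$, because $\cO^2/\ell$ is a direct summand of $\cO^2$. Hence $L'$ is projective, and so is a lattice. Finally, $L'$ and $L''$ agree after inverting $u$, and $u(1)=\pm1$. Thus $L'_+=L''_+$, and $L'$ has type $(k-1,l)$.
\end{proof}

\begin{remark}
The algebraic unknotting number $u_a(J)$ is the least $k+l$ such that $J$ is presented by a lattice of type $(k,l)$ \cite{BF3}. Put $\mu=\frac12\max_\omega(\eta_\omega(J)+\sigma_\omega(J))+\frac12\max_\omega(\eta_\omega(J)-\sigma_\omega(J))$. Then (A) and Proposition~\ref{prop:main} give $\max\{\mu,r(J)\}\leq u_a(J)\leq\max\{\mu,r(J)+2\}$.
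\end{remark}

We close this section by showing that both values allowed by Theorem~\ref{thm:main} occur.

\begin{example}\label{ex:sharp}
Let $J$ be the twist knot with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&-5\end{smallmatrix}\right)$. Its Alexander polynomial $11-5t-5t^{-1}$ has no roots on $S^1$. The knots $J\#J$ and $J\#-J$ are satellites with the same pattern. They have isomorphic Alexander modules and vanishing signature functions, with $s=0$ and $r=2$.

Since $J$ has unknotting number one, $J\#-J$ is unknotted by one crossing change of each sign. So $\gZ(J\#-J)=1$ by (B). The symmetrized Seifert form of $J\#J$ is rationally equivalent to $2\la1,1,-21,-21\ra$, which is anisotropic over $\Q_3$. By Taylor's bound \cite{Taylor}, which holds for locally flat surfaces \cite[Section 1.5]{FL1}, a $4\times4$ Seifert form of a knot with $\g\leq1$ has a nonzero isotropic vector. Hence $\gZ(J\#J)=2$.
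\end{example}

\section{Lower bounds on $\g$ and the satellite conjecture}

To pass from $\gZ$ to $\g$, we compare $s$ with the signature bound $\hs(J)\leq2\g(J)$, which is valid for locally flat surfaces \cite{Powell}.

\begin{lemma}\label{lem:hat}
Every knot $J$ satisfies $\hs(J)/2\leq s(J)\leq\hs(J)/2+r(J)$. If the roots of $\Delta_J$ on $S^1$ are simple, then $s(J)=\hs(J)/2$.
\end{lemma}

\begin{proof}
Away from the roots of $\Delta_J$ we have $\eta_\omega=0$, which gives the first inequality. Let $\omega\in S^1$ be a root, and let $L$ present $J$. On moving from $\omega$ to a nearby point $\omega'$, only the $\eta_\omega$ zero eigenvalues of $L_\omega$ can affect the signature. So $|\sigma_\omega|+\eta_\omega\leq|\sigma_{\omega'}|+2\eta_\omega$, and $\eta_\omega\leq r(J)$ by \eqref{eq:rank}. This gives the second inequality. If the root is simple, then $\eta_\omega=1$ and $\det L$ changes sign at $\omega$. The signatures on the two sides are then $\sigma_\omega+1$ and $\sigma_\omega-1$, so $|\sigma_\omega|+\eta_\omega\leq\hs(J)$.
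\end{proof}

\begin{thm}\label{thm:top}
Every knot $J$ satisfies
\[
\hs(J)/2\leq\g(J)\leq\gZ(J)\leq\max\{\hs(J)/2+r(J),\ \lceil r(J)/2\rceil+1\}.
\]
If the roots of $\Delta_J$ on $S^1$ are simple and $\hs(J)\geq r(J)+2$, then $\g(J)=\gZ(J)=\hs(J)/2$.
\end{thm}

\begin{proof}
Combine Theorem~\ref{thm:main}, Lemma~\ref{lem:hat} and the signature bound.
\end{proof}

Some hypothesis on the roots is needed in the second statement. Yanagida \cite{Yanagida} found positive 3-braid knots, which have $r\leq2$, with $\hs$ arbitrarily large and $\g=\hs/2+1$.

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
Write $r=r(P(K))$. The formula for $r$ in Theorem~\ref{thm:main} gives $r\leq r(P(U))+r(K)$.

(1) If $r=0$, then $P(K)$ is slice by (B). If $G=0$, then $P(K)$ is concordant to the slice knot $P(U)$. So assume $r,G\geq1$, in which case $\lceil r/2\rceil+1\leq G+r$. By (A) and (C),
\[
\hs(P(K))\leq\hs(P(U))+\hs(K)\leq2G.
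\]
Theorem~\ref{thm:top} now gives $\g(P(K))\leq G+r$.

(2) By the formula for $s$ and Lemma~\ref{lem:hat}, we have $s(P(K))\leq s(P(U))+s(K)\leq G$. By hypothesis, $\lceil r/2\rceil+1\leq G$. So Theorem~\ref{thm:main} gives $\g(P(K))\leq\gZ(P(K))\leq G$.
\end{proof}

\section{Contrast with the smooth setting}

The knots in this section are strongly quasipositive, so their smooth 4-genus $\gsm$ equals $g_3$. We use the classical formula for the signatures of a positive torus knot \cite{Litherland}. For generic $\tau\in(0,1)$, the number $-\sigma_{e^{2\pi i\tau}}(T_{p,q})$ is a signed count of the pairs of integers $0<j<p$, $0<j'<q$. A pair counts $+1$ if $\tau<j/p+j'/q<\tau+1$, and $-1$ otherwise.

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
We may assume $2\leq p<q$. The knot group has two generators, so $r(T_{p,q})\leq1$. The roots of the Alexander polynomial are simple. They are the numbers $e^{2\pi im/pq}$ with $m$ divisible by neither $p$ nor $q$. By the signature formula, the jumps at those roots with $0<m<p+q$ all have the same sign. Unless $(p,q)=(2,3)$, there are at least two such roots: take $m=1,2$ if $p\geq3$, and $m=1,3$ if $p=2$. Hence $\hs\geq4$, and Theorem~\ref{thm:top} applies. For the trefoil, $\hs/2=g_3=1$.

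Comparing the signed count with an area gives $|\sigma_{e^{2\pi i\tau}}(T_{p,q})|=2pq\,\tau(1-\tau)+O(p+q)$. So $\g(T_{p,q})=pq/4+O(p+q)$, whereas $g_3(T_{p,q})=(p-1)(q-1)/2$.
\end{proof}

We finish with two families from \cite[Section 4]{FMP}. Write $C_{2,q}$ for the $(2,q)$-cabling pattern, and $\|\tau\|$ for the distance from $\tau$ to the nearest integer. For odd $q>0$ and generic $\tau$, we have $-\sigma_{e^{2\pi i\tau}}(T_{2,q})=2\lfloor q\|\tau\|+\frac12\rfloor$.

\begin{example}[Cables of two-strand torus knots]\label{ex:cables}
Let $p,q\geq3$ be odd and let $J=C_{2,q}(T_{2,p})$. Then $r(J)\leq2$ and $\Delta_J(t)=\Delta_{T_{2,q}}(t)\Delta_{T_{2,p}}(t^2)$. The order of $t^2$ is odd at the roots of the first factor and even at the roots of the second, so all roots are simple. Taking $\tau$ near $1/4$ shows that $\hs(J)\geq4$. Theorem~\ref{thm:top} therefore gives
\[
\g(J)=\gZ(J)=\max_{\tau\text{ generic}}\Big(\big\lfloor q\|\tau\|+\tfrac12\big\rfloor+\big\lfloor p\|2\tau\|+\tfrac12\big\rfloor\Big).
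\]
Now let $q=2p+1$. Both terms are nondecreasing on $[0,1/4]$. On $[1/4,1/2]$, the arguments of the two floor functions add up to $p+1+\tau$. So the maximum is at most $p+1$, and this value is attained for $\tau$ slightly larger than $(2p-1)/(4p+2)$. Thus $\g(J)=p+1$, while $\gsm(J)=2p-1$.
\end{example}

\begin{example}[Iterated cables]
Fix an odd $p\geq3$. Let $K_0=T_{2,p}$ and $K_n=C_{2,q_n}(K_{n-1})$, where $q_n=2^{2n-1}(p+\frac13)+\frac13$. These are positive braid knots with $\gsm(K_n)=q_n-2^n$, and \cite{FMP} bounds the limit of $\g(K_n)/\gsm(K_n)$ by $2/3$. We have $r(K_n)\leq n+1$ and $q_{n-j}=4^{-j}q_n+O(1)$. Hence, for generic $\tau\in(0,1)$,
\[
\tfrac12\big|\sigma_{e^{2\pi i\tau}}(K_n)\big|=q_n\sum_{j\geq0}4^{-j}\|2^j\tau\|+O(n)=2q_n\tau(1-\tau)+O(n).
\]
The last step uses the classical identity $\sum_{j\geq0}4^{-j}\|2^j\tau\|=2\tau(1-\tau)$. By Theorem~\ref{thm:top}, $\g(K_n)=q_n/2+O(n)$. So the limit is exactly $1/2$.
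\end{example}

\end{document}
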